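# All-Pairs Lowest Common Ancestors in $\tilde O(n^{\omega})$ Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the all-pairs lowest common ancestor (LCA) problem, the input is a directed acyclic graph on $n$ vertices. For every two vertices that have a common ancestor, we must report one that has no other common ancestor among its descendants. The problem is at least as hard as Boolean matrix multiplication, and it has been open since 2001 whether it can be solved in matrix multiplication time. The best previous algorithm runs in $O(n^{2.447})$ time, and its exponent stays at $7/3$ even if the matrix multiplication exponent $\omega$ equals $2$.

We close this gap with a deterministic algorithm that runs in $\tilde O(n^{\omega})$ time, whatever the value of $\omega$. It uses only square matrix multiplication.

## 1 Introduction

A vertex $w$ of a directed acyclic graph (DAG) is a *common ancestor* of $u$ and $v$ if it has a path to both. It is a *lowest common ancestor* (LCA) if it has no path to another common ancestor. The *all-pairs LCA problem* asks for one LCA of every pair that has a common ancestor. It arises in inheritance hierarchies, lattice computations and genealogy [6].

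In a tree, linear preprocessing suffices for constant-time LCA queries [11]. In a DAG, a pair may have many LCAs, and even finding the pairs that have a common ancestor is as hard as Boolean matrix multiplication. *Some* common ancestor of every pair can be found in $\tilde O(n^\omega)$ time as a witness of a Boolean product [2], where $\omega$ is the matrix multiplication exponent. The difficulty is to find a lowest one. Bender et al. [6] gave the first subcubic algorithm in 2001. Whether $\tilde O(n^\omega)$ time suffices has been open since then; see Grandoni et al. [10].

**Our Results.** We solve all-pairs LCA deterministically in $\tilde O(n^\omega)$ time (Theorem 5.1). A polynomially faster algorithm would multiply Boolean matrices polynomially faster than $n^\omega$. With the bound on $\omega$ from [1], our running time is $O(n^{2.372})$. With the recently announced bound $\omega\le 9/4$ [15], it is $n^{9/4+o(1)}$. Our proof depends on neither bound.

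**Related Work.** To the best of our knowledge, the known bounds for general DAGs are as follows. Here $\omega(1,x,1)$ is the exponent of multiplying an $n\times n^x$ matrix by an $n^x\times n$ matrix.

| Algorithm | Exponent | Exponent if $\omega=2$ |
|---|---|---|
| Bender et al. [6] | $(3+\omega)/2$ | $5/2$ |
| Kowaluk and Lingas [12] | $2+1/(4-\omega)$ | $5/2$ |
| Czumaj, Kowaluk and Lingas [7] | $2+x$, where $\omega(1,x,1)=1+2x$ | $5/2$ |
| Grandoni et al. [10] | $1+2x<2.447$, where $\omega(1,x,1)=3x$ | $7/3$ |
| This paper | $\omega$ | $2$ |

The algorithms of [7, 12] find the last common ancestor in a topological order, by computing maximum witnesses of a Boolean product. Grandoni et al. gain speed by decomposing the DAG into chains and antichains.

Matrix multiplication time was known for special cases and relaxations. Kowaluk and Lingas [13] achieved it for pairs with a unique LCA, and Mathialagan, Vassilevska Williams and Xu [14] for pairs with at most two. Yuster [18] achieved it for finding a common ancestor that has internally disjoint paths to the two vertices. Every LCA has this property, but the converse fails.

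Mathialagan et al. also showed that *verifying* a given candidate for every pair needs $n^{2.5-o(1)}$ time under a hyperclique hypothesis. This does not conflict with our result, which depends on the freedom to choose where the search for an LCA starts.

**Our Techniques.** We adapt the strategy that Georgiadis, Graf, Italiano, Parotsidis and Uznański [9] developed for all-pairs $2$-reachability. They show that a pair only needs to test extremal separating edges that are determined by one endpoint. This reduces $n^3$ questions to $n^2$, which can be answered together by matrix multiplication. They also use codes to extract a witness from a matrix product, and they turn an arbitrary witness into an extremal one by a *recovery* pass that looks up other entries of the same table.

In our setting the $n^3$ questions are: does $w$ have a proper descendant that is a common ancestor of $u$ and $v$? We identify $\tilde O(n^2)$ questions that suffice for recovery and that can be arranged in dense blocks.

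Suppose that about $D$ vertices lie on paths from $w$ to $u$. Near $w$, we can replace $u$ by a *representative* from a set of $\tilde O(n/D)$ vertices. We cover the nearby ancestors of each representative by *clusters* of size $O(D)$. A label with polylogarithmically many values tells us when the search can be confined to one cluster. Each pair $(u,v)$ then needs one cluster on the side of $u$ and one representative on the side of $v$.

The main step is to choose the starting point so that the cluster depends on $v$ essentially only through its representative (Lemma 5.4). This leaves $\tilde O(n^2/D)$ distinct subproblems, each of size $O(D)$, and we solve them cluster by cluster.

Several ingredients are standard. Isolating witnesses is due to Seidel [16] and to Alon, Galil, Margalit and Naor [2, 3]. Listing witnesses by peeling is due to Aumann et al. [5]. Hitting large vertex sets with a small sample is common in path problems [17, 19]. We prove the versions that we need.

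**Organization.** Section 2 fixes notation, and Section 3 develops the tools for witnesses. Section 4 constructs the representatives, clusters and labels, and Section 5 presents the algorithm. Section 6 recalls the matching lower bound, and Section 7 gives extensions.

## 2 Preliminaries

Let $G=(V,E)$ be a DAG with $V=\{1,\dots,n\}$, numbered in topological order. We write $w\preceq z$ if there is a path, possibly of length $0$, from $w$ to $z$. In that case $w$ is an *ancestor* of $z$, and $z$ is a *descendant* of $w$. We write $w\prec z$ if also $w\ne z$. Define

$$A(u)=\{w: w\preceq u\},\qquad A(u,v)=A(u)\cap A(v),\qquad [w,u]=\{z: w\preceq z\preceq u\}.$$

An LCA of $u$ and $v$ is a $\preceq$-maximal element of $A(u,v)$. We call $[w,u]$ an *interval*. The *scale* of a nonempty set $S$ is $\lfloor\log_2|S|\rfloor$.

We work on a RAM with words of $O(\log n)$ bits, and $\tilde O$ hides factors polylogarithmic in $n$. We let $\omega\ge2$ be any constant such that $n\times n$ matrices with $O(\log n)$-bit integer entries can be multiplied in $\tilde O(n^\omega)$ time. If $\omega$ denotes the infimum of such constants, our bound reads $n^{\omega+o(1)}$. We first compute the relation $\preceq$ in $\tilde O(n^\omega)$ time [8].

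**Product families.** Given sets $P_1,\dots,P_n,Q_1,\dots,Q_n\subseteq V$, we call the $n^2$ sets $P_i\cap Q_j$ a *product family*. Members with different index pairs count as different members. For example, the intervals form a product family.

For any $X\subseteq V$, one matrix product gives the sizes $|S\cap X|$ of all members $S$. A second product gives the sums $\sum_{x\in S\cap X}x$. We say that $X$ *isolates* $S$ if $|S\cap X|=1$. The sum then identifies the isolated element.

## 3 Isolating and listing witnesses

To avoid randomization, we use a short code of large distance. It is the usual concatenation of a Reed–Solomon code with a Hadamard code; see also [4]. Let $L=\lceil\log_2 n\rceil+3$ and $\varepsilon=1/(2L)$, so that $(1+\varepsilon)^L<2$.

**Lemma 3.1.** *In $\tilde O(n)$ time we can construct a list $H$ of $O(L^4)$ functions $h:V\to\{0,1\}$ such that, for all $x\ne x'$, the fraction of $h\in H$ with $h(x)=h(x')$ is at most $(1+\varepsilon)/2$.*

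*Proof.* Let $\mathbb F$ be a field of characteristic $2$ with $2L^2\le|\mathbb F|<4L^2$. Let $f_x$ be the polynomial of degree less than $L$ whose coefficients are the binary digits of $x$. For $\alpha,\beta\in\mathbb F$, let $h_{\alpha,\beta}(x)$ be the inner product modulo $2$ of $\beta$ and $f_x(\alpha)$, viewed as bit vectors.

If $x\neq x'$, then $f_x(\alpha)=f_{x'}(\alpha)$ for at most an $\varepsilon$ fraction of the $\alpha$. For every other $\alpha$, exactly half of the $\beta$ give equal bits. ∎

The next lemma finds isolating sets and also bounds their size.

**Lemma 3.2.** *Given a product family and an integer $k\ge 0$ with $D=2^k\le n$, we can compute in $\tilde O(n^\omega)$ time $O(\log n)$ subsets of $V$, each of size at most $4n/D$, such that every member of scale $k$ is isolated by at least one of them.*

*Proof.* Suppose that $N>0$ members of scale $k$ have not yet been isolated. We find a set of size at most $4n/D$ that isolates at least $N/32$ of them. Then $O(\log n)$ repetitions suffice.

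All sums below range over these $N$ members. For $X\subseteq V$, write $c_S=|S\cap X|$ and define

$$\Psi_t(X)=2^{-t}\Big(\sum_S c_S-\frac{ND}{4n}|X|\Big)-\Big(\frac{1+\varepsilon}{4}\Big)^t\sum_S c_S(c_S-1).$$

Choose $h\in H$ and $b\in\{0,1\}$ uniformly, and let $X'=\{x\in X:h(x)=b\}$. Each element of $X$ survives with probability exactly $1/2$. Two distinct elements both survive with probability at most $(1+\varepsilon)/4$. Hence the expectation of $\Psi_{t-1}(X')$ is at least $\Psi_t(X)$. By trying all choices, with one matrix product each, we find an $X'$ with $\Psi_{t-1}(X')\ge\Psi_t(X)$.

Start with $X=V$ and $t=k+3\le L$. A member of size $c$, where $D\le c<2D$, contributes at least

$$\frac{c}{8D}-\frac{c(c-1)}{32D^2}\ \ge\ \frac{c}{16D}\ \ge\ \frac1{16}.$$

The term containing $|X|$ contributes $-N/32$. Thus $\Psi_{k+3}(V)\ge N/32$, and after $k+3$ steps we reach a set $X$ with

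$$\Psi_0(X)=\sum_S c_S(2-c_S)-\frac{ND}{4n}|X|\ \ge\ \frac N{32}.$$

The value $c(2-c)$ is $1$ for $c=1$ and at most $0$ for every other integer. So $X$ isolates at least $N/32$ members. The sum is at most $N$, which gives $|X|\le4n/D$. ∎

Applying the lemma to every scale recovers the deterministic computation of witnesses [2, 3].

**Corollary 3.3.** *Given a product family, we can compute in $\tilde O(n^\omega)$ time $O(\log^2n)$ sets such that every nonempty member is isolated by one of them. In particular, we obtain an element of every nonempty member.*

We also need to list small intervals in full when their second endpoints come from a small set.

**Lemma 3.4.** *Let $D=2^k\le n$, and let $Y\subseteq V$ have size $O((n/D)\log n)$. In $\tilde O(n^\omega)$ time we can list the elements of all intervals $[w,y]$ with $w\in V$, $y\in Y$ and $|[w,y]|<2D$.*

*Proof.* One matrix product identifies these intervals. Their total size is $O(n^2\log n)$. Let $R(w,y)$ be the part of $[w,y]$ that is not yet listed, and let $N=\sum|R(w,y)|$. It suffices to halve $N$ in $\tilde O(n^\omega)$ time.

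Let $\Pi$ be a partition of $V$ into at most $8D$ classes. Form a $0/1$ matrix with a row for each $x\in V$ and a column for each $(y,B)\in Y\times\Pi$. An entry is $1$ if $x\preceq y$ and $x\in B$. This matrix has $O(n\log n)$ columns. Multiplying the matrix of $\preceq$ by it gives all sizes $|[w,y]\cap B|$ in $\tilde O(n^\omega)$ time. Scaling row $x$ by $x$ gives the corresponding sums of elements. We subtract the contributions of the listed elements in $\tilde O(n^2)$ time, and so obtain the size and sum of every $R(w,y)\cap B$. In particular, we can evaluate

$$\Phi(\Pi)=\sum_{w,y}\ \sum_{B\in\Pi}|R(w,y)\cap B|\,\big(|R(w,y)\cap B|-1\big).$$

For the trivial partition, $\Phi\le2DN$. If we split all classes by a uniformly chosen $h\in H$, the expected new value of $\Phi$ is at most $(1+\varepsilon)/2$ times the old one. We try every $h$ and keep the best. After $k+3$ such steps there are at most $8D$ classes, and

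$$\Phi\le2DN\cdot\frac{2}{8D}=\frac N2 .$$

An element of $R(w,y)$ that shares its class with another element of $R(w,y)$ contributes at least $1$ to $\Phi$. So at least $N/2$ elements are alone in their classes, and we read them off the sums. ∎

## 4 Representatives, clusters and labels

In this section we attach a representative, a cluster and a label to every pair $w\preceq u$. The label can only decrease as $w$ moves toward $u$. As long as it stays the same, the moving vertex remains in the cluster.

### 4.1 Representatives

For each scale $k$, apply Lemma 3.2 to the family of intervals. Let $Y_{k,1},Y_{k,2},\dots$ be the resulting $O(\log n)$ sets, and let $Y_k$ be their union. Summing a geometric series gives

$$\Big|\bigcup_{j\ge k}Y_j\Big|=O\Big(\frac{n\log n}{2^k}\Big).\tag{1}$$

Let $w\preceq u$, and let $k$ be the scale of $[w,u]$. Take the first $i$ such that $Y_{k,i}$ isolates $[w,u]$. The *representative* $\operatorname{rep}(w,u)$ is the unique element of $Y_{k,i}\cap[w,u]$.

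### 4.2 Clusters

For a scale $k$ and a vertex $y\in Y_k$, let

$$P_{k,y}=\{w\preceq y: |[w,y]|<2^{k+1}\}.$$

If $w\in P_{k,y}$, then $[w,y]\subseteq P_{k,y}$. These intervals may overlap heavily. We show that, after dividing $P_{k,y}$ into a few levels, we can replace them by sets of linear total size.

**Lemma 4.1.** *For every $k$ and $y\in Y_k$, there are a level function $\ell_{k,y}:P_{k,y}\to\{1,\dots,k+1\}$, a collection of subsets of $P_{k,y}$ called clusters, and a cluster $C_{k,y}(w)$ for each $w\in P_{k,y}$, such that:*

*(a) each cluster has fewer than $2^{k+1}$ elements, and the sizes of the clusters sum to at most $2n$;*

*(b) if $w\in P_{k,y}$ and $z\in[w,y]$, then $\ell_{k,y}(z)\le\ell_{k,y}(w)$, and equality implies $z\in C_{k,y}(w)$.*

*These objects can be computed for all $k$ and $y$ in $\tilde O(n^\omega)$ total time.*

*Proof.* Fix $k$ and $y$. Call a vertex of $P_{k,y}$ *free* until it receives a level, and run Algorithm 1.

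> **Algorithm 1: Levels and clusters**
>
> For $i=1,\dots,k+1$:
>
> 1. Set $\theta_i=2^{k+1-i}$, and let $F_i$ be the set of vertices that are free now.
> 2. Visit each $p\in P_{k,y}$ once. If $[p,y]$ currently has at least $\theta_i$ free vertices, create the cluster $C=[p,y]\cap F_i$. Give level $i$ and cluster $C$ to all currently free vertices of $[p,y]$.

After $p$ is visited in stage $i$, the interval $[p,y]$ has fewer than $\theta_i$ free vertices. Initially it has fewer than $2\theta_1$. Hence $|[p,y]\cap F_i|<2\theta_i$ for all $p$ and $i$. Since $\theta_{k+1}=1$, every vertex eventually receives a level.

A cluster created in stage $i$ has fewer than $2\theta_i$ elements, and at least $\theta_i$ vertices stop being free when it is created. This proves (a).

For (b), suppose that $w$ receives level $i$ during the visit to $p$. Every $z\in[w,y]$ lies in $[p,y]$, so it has a level by the end of that visit. This level is at most $i$. If it equals $i$, then $z\in[p,y]\cap F_i=C_{k,y}(w)$.

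For each $k$, Lemma 3.4 lists all the required intervals. Their total size is $O(n^2\log n)$, and each stage scans each list a constant number of times. ∎

We call these the clusters *of order $k$*. Each is stored as a sorted list with its own identifier, even if another cluster has the same elements. By (1) and Lemma 4.1(a),

$$\sum_{C\text{ of order }k}|C|=O\Big(\frac{n^2\log n}{2^k}\Big).\tag{2}$$

### 4.3 Labels

Let $w\preceq u$, let $k$ be the scale of $[w,u]$, and let $r=\operatorname{rep}(w,u)$. Define $C(w,u)=C_{k,r}(w)$. This is well defined because $[w,r]\subseteq[w,u]$, so $w\in P_{k,r}$. By construction,

$$C(w,u)\subseteq A(\operatorname{rep}(w,u))\subseteq A(u).\tag{3}$$

For each of the sets $Y_{k,i}$, put

$$\varphi_i(w,u)=\begin{cases}0&\text{if }Y_{k,i}\cap[w,u]=\emptyset,\\ \ell_{k,y}(w)&\text{if }Y_{k,i}\cap[w,u]=\{y\},\\ k+2&\text{if }|Y_{k,i}\cap[w,u]|\ge2.\end{cases}$$

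The *label* of $(w,u)$ is

$$\lambda(w,u)=\Big(k,\ \sum_i\varphi_i(w,u)\Big).$$

Labels are compared lexicographically, and there are $O(\log^3n)$ possible labels. Two matrix products for each set $Y_{k,i}$ suffice to determine all representatives, clusters $C(w,u)$ and labels. So this takes $\tilde O(n^\omega)$ time.

**Lemma 4.2.** *If $w\preceq z\preceq u$, then $\lambda(z,u)\le\lambda(w,u)$. If equality holds, then $z\in C(w,u)$.*

*Proof.* We have $[z,u]\subseteq[w,u]$. If $[z,u]$ has smaller scale, then $\lambda(z,u)<\lambda(w,u)$. So assume that both intervals have scale $k$.

We claim that $\varphi_i(z,u)\le\varphi_i(w,u)$ for every $i$. This is immediate if $Y_{k,i}\cap[w,u]$ is empty or has at least two elements. If it equals $\{y\}$, then $Y_{k,i}\cap[z,u]$ is either empty or $\{y\}$. In the first case $\varphi_i(z,u)=0$, and in the second case Lemma 4.1(b) applies. This proves the inequality.

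If the labels are equal, then $\varphi_i(z,u)=\varphi_i(w,u)$ for every $i$. Take the index $i$ that defines $r=\operatorname{rep}(w,u)$. Then $\varphi_i(z,u)=\ell_{k,r}(w)\ge1$, so $Y_{k,i}\cap[z,u]=\{r\}$. Hence $z\in[w,r]$ and $\ell_{k,r}(z)=\ell_{k,r}(w)$. By Lemma 4.1(b), $z\in C(w,u)$. ∎

## 5 All-pairs LCA in DAGs

This section proves our main result.

**Theorem 5.1.** *Given a DAG with $n$ vertices, a deterministic algorithm finds in $\tilde O(n^\omega)$ time an LCA of every pair of vertices that has a common ancestor.*

We first reduce each pair to a search inside one cluster. We then bound the number of distinct searches, and finally carry them out together.

### 5.1 Reduction to a search inside a cluster

For a label $a$, let $W_a(u)=\{w\preceq u:\lambda(w,u)=a\}$. If $A(u,v)\ne\emptyset$, define

$$\mu(u,v)=\min\{\lambda(w,u):w\in A(u,v)\}.$$

Call the ordered pair $(u,v)$ *active* if $A(u,v)\neq\emptyset$ and $\mu(u,v)\le\mu(v,u)$. Two vertices with a common ancestor form an active pair in at least one order, so it suffices to treat active pairs.

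For each label $a$, apply Corollary 3.3 to the product family of all sets $W_a(u)\cap A(v)$. Let $\mathcal X_a$ be the resulting list of $O(\log^2n)$ isolating sets. Algorithm 2 specifies the choices made for one pair.

> **Algorithm 2: Starting vertex and request of an active pair $(u,v)$**
>
> 1. Let $a=\mu(u,v)$.
> 2. Choose $X\in\mathcal X_a$ that isolates $W_a(u)\cap A(v)$, and let $p$ be the isolated vertex.
> 3. Among the vertices $z\in A(u,v)$ with $p\preceq z$, choose one that minimizes $\lambda(z,v)$.
> 4. Let $C=C(p,u)$ and $y=\operatorname{rep}(z,v)$. Return the *starting vertex* $z$ and the *request* $(C,y)$.

**Lemma 5.2.** *Algorithm 2 can be executed for all active pairs in $\tilde O(n^\omega)$ total time.*

*Proof.* The value $\mu(u,v)$ is the least $a$ with $W_a(u)\cap A(v)\ne\emptyset$. So Step 1 takes one matrix product per label. Step 2 takes two products for each of the $O(\log^5n)$ combinations $(a,X)$.

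For Step 3, fix a combination $(a,X)$. With one Boolean product we compute, for all $u$, the set

$$U(u)=\{w\preceq u:\ p'\preceq w\text{ for some }p'\in X\cap W_a(u)\}.$$

Consider a pair $(u,v)$ that chose $(a,X)$. We claim that

$$U(u)\cap A(v)=\{w\in A(u,v):p\preceq w\}.$$

The inclusion $\supseteq$ holds because $p\in X\cap W_a(u)$. Conversely, suppose that $p'\preceq w\preceq v$ with $p'\in X\cap W_a(u)$. Then $p'\in X\cap W_a(u)\cap A(v)=\{p\}$, which proves the claim.

For each label $b$, apply Corollary 3.3 to the product family of all sets $U(u)\cap W_b(v)$. The pair $(u,v)$ takes the least $b$ for which its member is nonempty, and lets $z$ be the element found. There are polylogarithmically many triples $(a,X,b)$. Step 4 consists of lookups. ∎

**Lemma 5.3.** *Let an active pair $(u,v)$ have starting vertex $z$ and request $(C,y)$. Then*

$$\{w\in A(u,v):z\preceq w\}=\{w\in C\cap A(y):z\preceq w\}.$$

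*In particular, $z\in C\cap A(y)$. Every maximal element $x$ of $C\cap A(y)$ with $z\preceq x$ is an LCA of $u$ and $v$.*

*Proof.* By (3) we have $C\subseteq A(u)$, and $y\preceq v$. This gives the inclusion $\supseteq$.

For the other inclusion, let $w\in A(u,v)$ with $z\preceq w$. Then $p\preceq w\preceq u$, so Lemma 4.2 gives $\lambda(w,u)\le\lambda(p,u)=\mu(u,v)$. By the definition of $\mu$, equality holds. Hence $w\in C(p,u)=C$.

Similarly, $z\preceq w\preceq v$ gives $\lambda(w,v)\le\lambda(z,v)$. The vertex $w$ was a candidate in Step 3, so equality holds again. By Lemma 4.2 and (3), $w\in C(z,v)\subseteq A(y)$. This proves the identity.

Finally, let $x$ be as in the statement, so $x\in A(u,v)$. If $x\prec w$ for some $w\in A(u,v)$, then $z\preceq w$ and hence $w\in C\cap A(y)$. This contradicts the maximality of $x$. ∎

### 5.2 Counting the requests

There may be $\Theta(n^2)$ active pairs, so we cannot afford to scan a cluster for each of them. The next lemma shows that the larger the clusters are, the fewer distinct requests they receive.

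**Lemma 5.4.** *The number of distinct requests $(C,y)$ in which $C$ has order $k$ is $\tilde O(n^2/2^k)$.*

*Proof.* Let $(u,v)$ be an active pair that makes such a request, and let $a,X,p,z$ be its choices in Algorithm 2. Since $C=C(p,u)$ has order $k$, the first coordinate of $a=\lambda(p,u)$ is $k$. Since the pair is active,

$$\lambda(z,v)\ \ge\ \mu(v,u)\ \ge\ \mu(u,v)=a.$$

So $[z,v]$ has scale at least $k$, and $y\in\bigcup_{j\ge k}Y_j$. By (1), there are $O(n\log n/2^k)$ possibilities for $y$.

Moreover, $p\preceq z\preceq y\preceq v$. Therefore

$$\{p\}\ \subseteq\ X\cap W_a(u)\cap A(y)\ \subseteq\ X\cap W_a(u)\cap A(v)\ =\ \{p\}.$$

Thus $p$ is the unique element of $X\cap W_a(u)\cap A(y)$. The tuple $(a,X,u,y)$ therefore determines $p$, and with it the request $(C(p,u),y)$, without reference to $v$. The number of such tuples is

$$O(\log^5n)\cdot n\cdot O(n\log n/2^k)=\tilde O(n^2/2^k).\qquad∎$$

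### 5.3 Recovery of maximal elements

For a request $(C,y)$, a *recovery table* stores, for each $w\in C\cap A(y)$, a maximal element $T_{C,y}[w]$ of $C\cap A(y)$ with $w\preceq T_{C,y}[w]$. We build it from arbitrary witnesses, in the manner of the closure recovery of [9].

**Lemma 5.5.** *Suppose that a cluster $C$ of size $s$ occurs in $q$ distinct requests. Their recovery tables can be computed in $\tilde O(s^\omega+q\,s^{\omega-1})$ total time.*

*Proof.* For each $w\in C$ and each requested $y$, consider the set

$$\{x\in C:w\prec x\}\ \cap\ \{x\in C:x\preceq y\}.$$

Split the requests into $\lceil q/s\rceil$ groups of at most $s$. After padding, each group defines a product family over a ground set of size $s$. Corollary 3.3, with $s$ in place of $n$, finds an element $x(w,y)$ of every nonempty set. This takes $\tilde O(\lceil q/s\rceil s^\omega)$ time.

For each requested $y$, process the vertices $w\in C\cap A(y)$ in decreasing topological order, and set

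$$T_{C,y}[w]=\begin{cases}w&\text{if the set of }(w,y)\text{ is empty},\\ T_{C,y}[x(w,y)]&\text{otherwise}.\end{cases}$$

In the first case, $w$ is maximal in $C\cap A(y)$. In the second case, $x(w,y)$ is a proper descendant of $w$ in $C\cap A(y)$. Its entry has already been computed and is valid for $w$ as well. This pass takes $O(qs)$ time. ∎

> **Algorithm 3: All-pairs LCA**
>
> 1. Compute $\preceq$ and the representatives, clusters and labels of Section 4.
> 2. Execute Algorithm 2 for all active pairs.
> 3. Sort the requests by cluster identifier and vertex, and remove duplicates.
> 4. For every cluster, compute the recovery tables of its requests.
> 5. For an active pair with starting vertex $z$ and request $(C,y)$, output $T_{C,y}[z]$.

*Proof of Theorem 5.1.* The output is correct by Lemma 5.3. Steps 1 and 2 take $\tilde O(n^\omega)$ time, by Section 4 and Lemma 5.2. Steps 3 and 5 take $\tilde O(n^2)$ time.

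For Step 4, fix $k$ and let $D=2^k$. Let $q_C$ be the number of distinct requests containing the cluster $C$. Clusters of order $k$ have fewer than $2D$ elements. By Lemma 5.5, equation (2) and Lemma 5.4, the time spent on them is, up to polylogarithmic factors,

$$\sum_{C\text{ of order }k}\big(|C|+q_C\big)\,|C|^{\omega-1}\ \le\ (2D)^{\omega-1}\cdot\tilde O\Big(\frac{n^2}{D}\Big)\ =\ \tilde O\big(n^2D^{\omega-2}\big).$$

Since $D\le n$ and $\omega\ge2$, this is $\tilde O(n^\omega)$. There are $O(\log n)$ values of $k$. ∎

## 6 Matching lower bound

The hardness of all-pairs LCA goes back to Bender et al. [6]. We recall a direct reduction from Boolean matrix multiplication.

Given Boolean $n\times n$ matrices $M$ and $M'$, create vertices $x_i,u_i,v_i$ for $1\le i\le n$. Add the edge $(x_t,u_i)$ if $M[i,t]=1$, and the edge $(x_t,v_j)$ if $M'[t,j]=1$. Then $u_i$ and $v_j$ have an LCA exactly when entry $(i,j)$ of the Boolean product is $1$. So an all-pairs LCA algorithm with running time $f(n)$ multiplies Boolean matrices in $f(3n)+O(n^2)$ time.

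## 7 Extension to ancestor-closed sets and general digraphs

Call $I\subseteq V$ *ancestor-closed* if $A(w)\subseteq I$ for every $w\in I$.

**Corollary 7.1.** *Given a DAG on $n$ vertices and ancestor-closed sets $I_1,\dots,I_n,J_1,\dots,J_n$, we can find a maximal element of every nonempty $I_i\cap J_j$ deterministically in $\tilde O(n^\omega)$ time.*

*Proof.* For each of the $2n$ sets, add a new sink with an edge from every element of the set. The common ancestors of the sinks of $I_i$ and $J_j$ are exactly the elements of $I_i\cap J_j$. Apply Theorem 5.1. ∎

For every fixed $r\ge2$, this gives an LCA of every $r$-tuple that has a common ancestor in $\tilde O(n^{\omega+r-2})$ time. Split the $n^{r-1}$ sets $A(u_1)\cap\dots\cap A(u_{r-1})$ into groups of $n$, and apply the corollary to each group together with the sets $A(u_r)$.

In a digraph with cycles, call a common ancestor $w$ lowest if every common ancestor reachable from $w$ is strongly connected with $w$. Applying Theorem 5.1 to the DAG of strongly connected components solves this version in $\tilde O(n^\omega)$ time.

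## 8 Concluding remarks

We have shown that lowest common ancestors of all pairs in a DAG can be found deterministically in matrix multiplication time, up to polylogarithmic factors. We made no attempt to reduce these factors, and they are large. It would be interesting to match the $O(n^\omega\log n)$ bound known for unique LCAs [13].

Our algorithm has little control over which LCA it returns, because Lemma 5.4 depends on starting from an isolated witness. We do not know whether two LCAs can be listed in $\tilde O(n^\omega)$ time for every pair that has at least two.
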